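\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Reach}{Reach}
\DeclareMathOperator{\dw}{dagw}
\DeclareMathOperator{\nmdw}{nm\text{-}dagw}
\DeclareMathOperator{\kw}{kw}
\DeclareMathOperator{\dtw}{dtw}
\DeclareMathOperator{\ent}{ent}
\newcommand{\olG}{\overline{G}}
\newcommand{\sq}{\subseteq}
\newcommand{\sm}{\setminus}
\renewcommand{\phi}{\varphi}

\title{Graph Searching, Imperfect Information\\ and the Cost of Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Puchala and Rabinovich proved that if $k$ cops capture one robber on a directed graph in a monotone way, then $kr$ cops capture $r$ robbers in a monotone way. We remove monotonicity from the hypothesis: if $k$ cops capture one robber in \emph{any} way, then $r(675k+2)$ cops capture $r$ robbers monotonically. The order $kr$ is optimal. The core of the result is the case $r=1$. It answers the open question whether the monotonicity costs of DAG-width are bounded by any function: they are linear.

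For games with bounded imperfect information it follows that the powerset graph has bounded DAG-width as soon as the game graph has bounded non-monotone DAG-width. We also show that the powerset construction preserves bounded directed tree-width.

Finally, we settle the conjecture of Hunter and Kreutzer that DAG-width and Kelly-width are within constant factors of each other. DAG-width is at most linear in Kelly-width, but there are graphs of DAG-width at most six and arbitrarily large Kelly-width.
\end{abstract}

\section{Introduction}

Several measures for the structural complexity of directed graphs were introduced in order to solve parity games. Two of the best known are DAG-width~\cite{BDHK06,BDHKO12} and Kelly-width~\cite{HK08}. Like tree-width, they are described by games in which cops chase a robber through the graph. A cop strategy gives rise to a decomposition of the graph if it is \emph{monotone}, that is, if the robber never regains a vertex that he has lost. Monotonicity is therefore part of the definition of DAG-width.

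This requirement is hard to maintain when strategies are transferred from one graph or game to another. Puchala and Rabinovich~\cite{PR17} met the difficulty in their study of parity games with imperfect information. Such games are reduced to games with perfect information by the powerset construction~\cite{Rei84}. If the uncertainty of the player is bounded by $r$, a cop strategy is easily lifted to the powerset graph, but the lifted strategy need not be monotone. Their main technical theorem overcomes this. It turns a monotone strategy for $k$ cops against one robber into a monotone strategy for $kr$ cops against $r$ robbers, and this bounds the DAG-width of the powerset graph.

Behind this lies a basic question: how many additional cops does monotonicity cost? None are needed for tree-width~\cite{ST93}, and directed path-width behaves similarly~\cite{Bar06}. For DAG-width, Kreutzer and Ordyniak~\cite{KO08} constructed graphs on which $3p-1$ cops win but $4p-2$ are needed to win monotonically. Whether the costs are bounded by any function was left open in \cite{KO08,BDHKO12,PR17}. The closest earlier result is due to Kaiser, Kreutzer, Rabinovich and Siebertz~\cite{KKRS14}, see also~\cite{AKKRS15}. They showed that a \emph{weakly monotone} strategy for $k$ cops yields a monotone one for $O(k^2)$ cops, and deduced that DAG-width is at most quadratic in Kelly-width. We know of no earlier bound for arbitrary strategies.

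The algorithmic background has changed since~\cite{PR17}. Polynomial-time algorithms for all parity games with perfect information were announced in 2026 by OpenAI and by Hajiaghayi and Mittal; see Comin~\cite{Com26} for references and explicit bounds. With these, bounded imperfect information needs no width restriction to be tractable. The structural questions are not affected, and they are our subject.

\paragraph*{Organization and results.}
Section~\ref{sec:prelim} fixes the notation. In Section~\ref{sec:robbers} we state our main result, Theorem~\ref{thm:main}:
\[
\dw_r(G)\le r\cdot\bigl(675\cdot\nmdw(G)+2\bigr).
\]
Here $\nmdw(G)$ is the number of cops needed against one robber without any monotonicity, and $\dw_r(G)$ is the number needed to capture $r$ robbers monotonically. The bound is optimal up to the constant. Our work goes into the case $r=1$; the passage to $r$ robbers is then the theorem from~\cite{PR17}. In the same section we draw the consequences for the powerset construction. We also show that it preserves bounded directed tree-width, which was asked in~\cite{PR17}.

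The proof has two steps, connected by a linear order on the vertices in which every strongly connected set can be cut off from all larger vertices by few cops. Section~\ref{sec:order} obtains such an order from an arbitrary winning strategy, and Section~\ref{sec:monotone} obtains a monotone strategy from the order. We build on several known ideas. Uncrossing by submodularity is the classical tool for monotonicity~\cite{BS91,ST93}. Our orders relax the elimination orders of~\cite{HK08} and are close in spirit to the tree-like decompositions for weakly monotone strategies in~\cite{KKRS14}. Omitting cop placements inside a protected set, and catching up on them later, is taken from~\cite{PR17}. The main new tool is a family of sets, called \emph{fed}, whose boundaries can be occupied without letting cops accumulate.

Section~\ref{sec:kelly} is about Kelly-width. Hunter and Kreutzer~\cite{HK08} conjectured that it is within a constant factor of DAG-width. We prove that DAG-width is linearly bounded in Kelly-width, and that no bound holds in the other direction.

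\section{Preliminaries}\label{sec:prelim}

Graphs are finite, directed and non-empty. A set $S$ of vertices is \emph{strongly connected} if it is non-empty and the induced subgraph $G[S]$ is strongly connected; singletons qualify. A \emph{component} is a maximal strongly connected set. We write $\Reach_G(v)$ for the set of vertices reachable from $v$ in $G$.

\subsection{Boundaries and orders}

Let $G=(V,E)$. For $A\sq V$, let $N[A]$ consist of $A$ and all successors of vertices in $A$. The \emph{boundary} of $A$ is $\partial A=N[A]\sm A$, and $d(A)=|\partial A|$. Boundaries are always taken in the whole graph $G$. Both $\partial(A\cup B)$ and $\partial(A\cap B)$ are contained in $\partial A\cup\partial B$. For every $M\sq V$, the function
\[
A\mapsto|\partial A\cap M|=|N[A]\cap M|-|A\cap M|
\]
is submodular. In particular $d(A\cup B)+d(A\cap B)\le d(A)+d(B)$.

Let $W\sq V$. We use four notions.
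\begin{itemize}
\item $Z\sq W$ is \emph{closed in} $W$ if no edge leads from $Z$ to $W\sm Z$.
\item $Z\sq V$ is \emph{thin for} $W$ if $d(R\cap Z)\le d(R)$ for all $R\sq W$.
\item $X\sq V$ is \emph{sparse in} $W$ if $|X\cap R|\le 4d(R)$ for all $R\sq W$.
\item Given a linear order on $W$, the set $W$ is \emph{$K$-tame} if for every strongly connected $S\sq W$ there is a set $Q$ with $S\sq Q\sq W$, $\max Q=\max S$ and $d(Q)\le K$.
\end{itemize}

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(1)]
\item If $d(Z\cup R)\ge d(Z)$ for all $R\sq W$, then $Z$ is thin for $W$.
\item The intersection of two sets that are thin for $W$ is thin for $W$.
\item If $Z$ is closed in $W$, then $Z$ is thin for $W$ and $\partial Z\sq\partial W$.
\item If $W$ is $K$-tame and $Z\sq W$ is thin for $W$ or an initial segment of $W$, then $Z$ is $K$-tame.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) follows from submodularity, and (2) by intersecting with the two sets one after the other. In (3), no vertex of $\partial Z$ lies in $W$. A vertex of $\partial(R\cap Z)$ thus lies outside $W$ or in $Z\sm R$, and in both cases it belongs to $\partial R$. For (4), replace $Q$ by $Q\cap Z$.
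\end{proof}

\subsection{Graph searching games}

\paragraph*{DAG-width.}
The robber first chooses a vertex, and there are no cops on the graph. In a position $(C,v)$ the cops occupy the set $C$ and the robber occupies $v\notin C$. The $k$ cops announce a set $C'$ with $|C'|\le k$. The robber then chooses $v'\in\Reach_{G-(C\cap C')}(v)\sm C'$, and the play continues from $(C',v')$. He is captured if there is no such vertex. The move of the cops is \emph{monotone} if $\Reach_{G-(C\cap C')}(v)$ contains no vertex of $C\sm C'$. The least number of cops that can force a capture is the \emph{non-monotone DAG-width} $\nmdw(G)$. The least number that can do so by monotone moves is the \emph{DAG-width} $\dw(G)$.

The \emph{territory} of the robber in position $(C,v)$ is $U=\Reach_{G-C}(v)$; note that $\partial U\sq C$. We say that the cops \emph{add} a set $F$ if they announce $\partial U\cup F$. This move is monotone and uses $|\partial U\cup F|$ cops. The next territory $U'$ satisfies
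\begin{equation}\label{eq:add}
U'\sq U\sm F\qquad\text{and}\qquad\partial U'\sq\partial U\cup F.
\end{equation}

\paragraph*{Multiple robbers.}
In the game with $r$ robbers from~\cite{PR17}, the robbers occupy a set $R$ of at most $r$ vertices. After the announcement of $C'$ they may move to any set of at most $r$ vertices outside $C'$ that are reachable from $R$ in $G-(C\cap C')$. The move of the cops is monotone if no vertex of $C\sm C'$ is reachable in this way. The least number of cops that capture all robbers by monotone moves is $\dw_r(G)$. Thus $\dw_1(G)=\dw(G)$.

\paragraph*{Kelly-width.}
Given a linear order on $V$, the \emph{support} of $v$ is the set of vertices larger than $v$ that are reachable from $v$ by a path whose inner vertices are smaller than $v$. The \emph{Kelly-width} $\kw(G)$ is the least $k$ such that, for some order, all supports have fewer than $k$ elements~\cite{HK08}.

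\paragraph*{Directed tree-width.}
A \emph{haven of order $k$} assigns to every $X\sq V$ with $|X|<k$ a component $\beta(X)$ of $G-X$ such that $X\sq X'$ implies $\beta(X')\sq\beta(X)$. A graph with a haven of order $k$ has directed tree-width $\dtw(G)\ge k-1$, and a graph without one has $\dtw(G)=O(k)$~\cite{JRST01}.

\subsection{Powerset construction}

Let $G$ be the graph of a game in which every class of indistinguishable positions has at most $r$ elements. We then say that imperfect information is \emph{bounded by $r$}. The vertices of the \emph{powerset graph} $\olG$ are non-empty subsets of these classes, so every vertex of $G$ belongs to at most $2^{r-1}$ of them. If $(S,T)$ is an edge of $\olG$, then every $t\in T$ has a predecessor in $S$. We need no further details of the construction, but we use the following results.

\begin{theorem}[Puchala and Rabinovich~\cite{PR17}]\label{thm:PR}
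Let $r\ge1$.
\begin{enumerate}[(1)]
\item Every graph $G$ satisfies $\dw_r(G)\le r\cdot\dw(G)$.
\item For every $k\ge1$ there is a graph $G$ with $\dw(G)=2k$ and $\dw_r(G)\ge r(k-1)/2$.
\item If imperfect information is bounded by $r$, then $\nmdw(\olG)\le r\,2^{r-1}\nmdw(G)$.
\end{enumerate}
\end{theorem}

\section{Multiple robbers and bounded imperfect information}\label{sec:robbers}

\begin{theorem}\label{thm:main}
If $\nmdw(G)\le k$, then $\dw(G)\le 675k+2$. More generally, $\dw_r(G)\le r(675k+2)$ for all $r\ge1$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:order} below, $V$ is $27k$-tame under some order. By Theorem~\ref{thm:monotone}, $\dw(G)\le25\cdot27k+2$. Now apply Theorem~\ref{thm:PR}(1).
\end{proof}

Since $\nmdw(G)\le\dw(G)$, Theorem~\ref{thm:PR}(2) shows that the order $kr$ cannot be lowered. Before proving the two theorems just used, we give some applications. The first follows from Theorem~\ref{thm:main}, applied to $\olG$, and Theorem~\ref{thm:PR}(3).

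\begin{corollary}
If imperfect information is bounded by $r$ and $\nmdw(G)\le k$, then $\dw(\olG)\le 675\,k\,r\,2^{r-1}+2$.
\end{corollary}

The entanglement $\ent(G)$ of a graph satisfies $\nmdw(G)\le\ent(G)+1$ by~\cite{BDHK06}. This gives the second application.

\begin{corollary}
Every graph satisfies $\dw(G)\le675\cdot\ent(G)+677$.
\end{corollary}

Directed tree-width is more general than all these measures. It can be handled by a separate, short argument.

\begin{theorem}\label{thm:dtw}
Let imperfect information be bounded by $r$, and let $k\ge1$. If $\olG$ has a haven of order greater than $r\,2^{r-1}(k-1)$, then $G$ has a haven of order $k$. Consequently $\dtw(\olG)=O\bigl(r\,2^r(\dtw(G)+1)\bigr)$.
\end{theorem}
\begin{proof}
Let $\beta$ be the haven in $\olG$. For $X\sq V$ with $|X|\le r(k-1)$, let $\overline X$ be the set of vertices of $\olG$ that meet $X$. Then $|\overline X|\le2^{r-1}|X|$, so $\beta(\overline X)$ is defined. Let $L(X)$ be the graph whose vertices are the pairs $(S,s)$ with $s\in S\in\beta(\overline X)$, and which has an edge from $(S,s)$ to $(T,t)$ whenever $(S,T)$ is an edge of $\olG$ and $(s,t)$ is an edge of $G$. Call a component of $L(X)$ a \emph{source} if no edge enters it from the rest of $L(X)$.

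Paths in $\beta(\overline X)$ can be lifted to $L(X)$ backwards from any pair over their last vertex. As $\beta(\overline X)$ is strongly connected, every source contains a pair $(S,s)$ for each $S\in\beta(\overline X)$. Hence $L(X)$ has between $1$ and $r$ sources. If $X\sq X'$, then $L(X')$ is an induced subgraph of $L(X)$. Every source of $L(X)$ meets it in a non-empty set closed under predecessors in $L(X')$, and so contains a source of $L(X')$.

Start with $X_0=\emptyset$. As long as there is an $X$ with $|X|<k$ such that $L(X_0\cup X)$ has more sources than $L(X_0)$, add $X$ to $X_0$. This happens at most $r-1$ times, so all sets considered have size at most $r(k-1)$. Now fix a source $\Gamma$ of $L(X_0)$. For $|X|<k$, it contains exactly one source $\Gamma(X)$ of $L(X_0\cup X)$. By this uniqueness, $X\sq X'$ implies $\Gamma(X')\sq\Gamma(X)$. The second coordinates of the pairs in $\Gamma(X)$ form a strongly connected set in $G-X$. Assigning to $X$ the component of $G-X$ that contains them gives a haven of order $k$.

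For the last statement take $k=\dtw(G)+2$.
\end{proof}

\section{From arbitrary strategies to orders}\label{sec:order}

\begin{theorem}\label{thm:order}
If $\nmdw(G)\le k$, then $V$ is $27k$-tame under some linear order.
\end{theorem}

We first describe the idea. A winning strategy provides a ranked list of sets with small boundary, each of which can be broken into pieces of lower rank. If we follow it and keep all vertices that were used for breaking, too many of them may end up inside one later set of the list. We prevent this by keeping these vertices sparse in all sets of lower rank. To maintain sparseness, new vertices must be chosen outside of the regions that are already crowded. The next subsection constructs such regions. It is used again in Section~\ref{sec:monotone}.

\subsection{Fed sets}

Fix two sets $X,Y\sq V$ and define
\[
\phi(A)=2d(A)-|X\cap A|-2|Y\cap N[A]|=2|\partial A\sm Y|-|X\cap A|-2|Y\cap A|.
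\]
By the first expression, $\phi-2d$ does not increase when $A$ grows. By the second, $\phi$ is submodular. A set $Z$ is \emph{fed} (by $X$ and $Y$) if
\[
\phi(Z)\le\phi(A)+2|\partial A\cap Z|\qquad\text{for all }A\sq Z.
\]
The empty set is fed. Informally, every vertex of $X$ supplies one unit of flow and every vertex of $Y$ two, vertices of $Z$ have capacity four, and $Z$ is fed if two units can be delivered to each boundary vertex. The proofs use only the inequality.

\begin{lemma}\label{lem:fed}
Let $Z$ be fed.
\begin{enumerate}[(1)]
\item $d(Z)\le|X|/2+|Y|$.
\item $\phi(A\cup Z)\le\phi(A)+2|\partial A\cap Z|$ for all $A\sq V$.
\item If $Z\sq Z'$ and $\phi(Z')\le\phi(C)$ for all $C$ with $Z\sq C\sq Z'$, then $Z'$ is fed.
\end{enumerate}
\end{lemma}
\begin{proof}
Taking $A=\emptyset$ in the definition gives $\phi(Z)\le0$, and hence (1). For (2), note that $\partial(A\cap Z)\cap Z\sq\partial A$. Therefore
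\[
\phi(A\cup Z)\le\phi(A)+\phi(Z)-\phi(A\cap Z)\le\phi(A)+2|\partial A\cap Z|.
\]
In (3), every $A\sq Z'$ satisfies $\phi(Z')\le\phi(A\cup Z)\le\phi(A)+2|\partial A\cap Z'|$ by (2).
\end{proof}

A fed set $Z$ is \emph{maximal for} $W$ if there is no fed set $Z'$ with $Z\subsetneq Z'\sq Z\cup W$. We write $e_Z(R)=|\partial R\sm N[Z]|$. The next lemma says that a maximal set leaves room for new cops outside of it.

\begin{lemma}\label{lem:maximal}
Let $Z$ be maximal for $W$, and let $R\sq W$.
\begin{enumerate}[(1)]
\item If $R\not\sq Z$, then $d(Z\cup R)>d(Z)$ and $\partial R\not\sq Y$. In particular, $Z$ is thin for $W$.
\item $|(\partial Z\cup Y)\cap(R\sm Z)|\le e_Z(R)$.
\item If $X$ is sparse in $W$, then $|X\cap R|\le4d(R)-2e_Z(R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A set that minimizes $\phi$ among the sets between $Z$ and $Z\cup W$ is fed by Lemma~\ref{lem:fed}(3). So $Z$ is the only such set, and
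\begin{equation}\label{eq:strict}
\phi(Z\cup R)>\phi(Z)\qquad\text{whenever }R\sq W\text{ and }R\not\sq Z.
\end{equation}
Each of $d(Z\cup R)\le d(Z)$ and $\partial R\sq Y$ implies $\phi(Z\cup R)\le\phi(Z)$. This proves (1).

The set $\partial(Z\cup R)\sm Y$ is contained in the union of $\partial Z\sm(Y\cup R)$ and $\partial R\sm N[Z]$. With \eqref{eq:strict} we obtain
\[
0\le\phi(Z\cup R)-\phi(Z)\le2e_Z(R)-2|(\partial Z\sm Y)\cap R|-2|Y\cap(R\sm Z)|,
\]
which is (2).

For (3), put
\[
\chi(A)=4d(A)-2e_Z(A)-|X\cap A|=2d(A)+2|\partial A\cap N[Z]|-|X\cap A|.
\]
We may assume that $R$ minimizes $\chi$ among the subsets of $W$, and we have to show $\chi(R)\ge0$. We claim that $Z'=Z\cup R$ is fed. Consider the submodular function $\psi(A)=\phi(A)+2|\partial A\cap Z'|$. For $C\sq R$ we have
\begin{align*}
\chi(C)-\psi(C)&=2|\partial C\cap N[Z]|-2|\partial C\cap Z'|+2|Y\cap N[C]|\\
&\le2|\partial R\cap(N[Z]\sm Z')|+2|Y\cap N[R]|,
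\end{align*}
because a vertex of $\partial C$ outside $Z'$ lies in $\partial R$. Equality holds for $C=R$, as $\partial R\cap Z'\sq Z$. Since $\chi(C)\ge\chi(R)$, it follows that $\psi(C)\ge\psi(R)$. Now let $A\sq Z'$. Submodularity and Lemma~\ref{lem:fed}(2) give
\[
\psi(A)\ge\psi(A\cup R)+\psi(A\cap R)-\psi(R)\ge\psi(A\cup R)\ge\phi(A\cup R\cup Z)=\phi(Z').
\]
So $Z'$ is fed, and maximality yields $R\sq Z$. Then $e_Z(R)=0$, and $\chi(R)\ge0$ because $X$ is sparse in $W$.
\end{proof}

\subsection{Preparing the strategy}

For the rest of this section assume $\nmdw(G)\le k$.

\begin{lemma}\label{lem:list}
There are sets $S_1,\dots,S_n=V$ and $Y_1,\dots,Y_n$ such that, for every $j$, we have $|Y_j|\le k$ and $\partial S_j\sq Y_j$, and for every $u\in S_j\sm Y_j$ there is an $i<j$ with $\Reach_{G-Y_j}(u)\sq S_i$.
\end{lemma}
\begin{proof}
List the positions from which $k$ cops can force a capture, ordered by the number of rounds they need. Let $(C,v)$ be the $j$th position and $C'$ an optimal announcement in it. Put $S_j=\Reach_{G-(C\cap C')}(v)$ and $Y_j=C'$. For $u\in S_j\sm Y_j$, the position $(C',u)$ has an index $i<j$, and $\Reach_{G-C'}(u)\sq S_i$. All positions $(\emptyset,u)$ are in the list, so we can append $S_n=V$ with $Y_n=\emptyset$.
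\end{proof}

\begin{lemma}\label{lem:saturate}
There are sets $T_j\supseteq S_j$, for $1\le j\le n$, with the following properties.
\begin{enumerate}[(1)]
\item $d(T_j)\le k$, and $T_j$ is thin for $T_i$ for all $i<j$.
\item If $Z\supseteq S_j$ is fed by some $X$ and $Y$ and is maximal for all $T_i$ with $i<j$, then $T_j\sq Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $T_1,\dots,T_{j-1}$ are defined, and start with $A=S_j$. As long as there are $i<j$ and $A'\ne A$ such that $A'$ minimizes $d$ among the sets between $A$ and $A\cup T_i$, replace $A$ by $A'$. Let $T_j$ be the final set. The value $d(A)$ never increases, and at the end $d(T_j\cup R)\ge d(T_j)$ for all $R\sq T_i$ and $i<j$. This gives (1).

For (2), consider one replacement and assume $A\sq Z$. Then $d(Z\cap A')\ge d(A')$ by the choice of $A'$, so $d(Z\cup A')\le d(Z)$ by submodularity. Lemma~\ref{lem:maximal}(1), applied to $R=A'\sm A\sq T_i$, shows $A'\sq Z$.
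\end{proof}

A \emph{$j$-frame} is a set $T\sq T_j$ with $d(T)\le k$ that is thin for all $T_i$ with $i<j$. If $T$ is a $j$-frame and $i<j$, then $T\cap T_i$ is an $i$-frame. Indeed, $d(T\cap T_i)\le d(T_i)\le k$, and thinness follows from Lemma~\ref{lem:basic}(2).

\subsection{Constructing the order}

Theorem~\ref{thm:order} is the case $j=n$ and $U=T=V$ of the following lemma.

\begin{lemma}\label{lem:order}
Let $T$ be a $j$-frame, $U\sq T$ and $X=\partial U\cap T$. Assume that $|X|\le12k$ and that $X$ is sparse in all $T_i$ with $i<j$. Then $U$ is $27k$-tame under some linear order.
\end{lemma}
\begin{proof}
We use induction on $j$. Note that $d(U)\le|X|+d(T)\le13k$. Consider sets fed by $X$ and $Y=Y_j$. By Lemma~\ref{lem:fed}(1), their boundaries have size at most $7k$.

\smallskip\noindent\emph{A chain of fed sets.}
We construct fed sets $\emptyset=Z_0\subsetneq Z_1\subsetneq\dots\subsetneq Z_m$ with $T_j\sq Z_m$. Suppose that $Z_{l-1}$ does not yet contain $T_j$.

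If $Z_{l-1}$ is not maximal for some $T_i$ with $i<j$, let $i(l)$ be the least such $i$. Let $Z_l$ be an inclusion-maximal fed set between $Z_{l-1}$ and $Z_{l-1}\cup T_{i(l)}$. We call this a \emph{large step}. Here $Z_l$ is maximal for $T_{i(l)}$, and $Z_{l-1}$ is maximal for all $T_h$ with $h<i(l)$.

Otherwise $Z_{l-1}$ is maximal for all $T_i$ with $i<j$. For $u\in S_j\sm Y$, the set $\Reach_{G-Y}(u)$ lies in one of these sets and has its boundary in $Y$. By Lemma~\ref{lem:maximal}(1) it is contained in $Z_{l-1}$. Thus $S_j\sm Y\sq Z_{l-1}$. By Lemma~\ref{lem:saturate}(2) there is a vertex $y\in S_j\sm Z_{l-1}$. All its successors lie in $S_j\cup Y\sq Z_{l-1}\cup Y$. So $Z_l=Z_{l-1}\cup\{y\}$ satisfies $\phi(Z_l)\le\phi(Z_{l-1})$ and is fed by Lemma~\ref{lem:fed}(3). We call this a \emph{small step}.

\smallskip\noindent\emph{Applying the induction hypothesis.}
For a large step $l$, define
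\[
T'=T\cap T_{i(l)},\qquad U_l=(U\cap T'\cap Z_l)\sm\partial Z_{l-1},\qquad X'=\partial U_l\cap T'.
\]
Then $T'$ is an $i(l)$-frame and $X'\sq X\cup\partial Z_{l-1}\cup\partial Z_l$. Sparseness gives $|X\cap T'|\le4k$, and Lemma~\ref{lem:maximal}(2) gives $|\partial Z_l\cap T'|\le d(T')\le k$. Hence $|X'|\le4k+7k+k=12k$.

Let $h<i(l)$ and $R\sq T_h$. Put $R'=R\cap T'$ and $e=e_{Z_{l-1}}(R')$. Since $R'\sq T_h\cap T_{i(l)}$, Lemma~\ref{lem:maximal} applies to $R'$ with both $Z_{l-1}$ and $Z_l$. Moreover $e_{Z_l}(R')\le e$. We obtain
\begin{align*}
|X'\cap R|&\le|X\cap R'|+|\partial Z_{l-1}\cap R'|+|\partial Z_l\cap R'|\\
&\le\bigl(4d(R')-2e\bigr)+e+e=4d(R')\le4d(R),
\end{align*}
where the last inequality holds because $T'$ is thin for $T_h$. So $X'$ is sparse in $T_h$. By the induction hypothesis, $U_l$ is $27k$-tame under some order $<_l$.

\smallskip\noindent\emph{The order.}
The sets $P_l=U\cap(Z_l\sm Z_{l-1})$ partition $U$. Order $U$ so that $P_1<P_2<\dots<P_m$. For a large step, $P_l\sm\partial Z_{l-1}$ is contained in $U_l$. Within $P_l$, put these vertices first, ordered by $<_l$, and then the vertices of $P_l\cap\partial Z_{l-1}$ in any order.

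Let $S\sq U$ be strongly connected with $v=\max S\in P_l$. If step $l$ is small or $v\in\partial Z_{l-1}$, take $Q=\{u\in U\mid u\le v\}$. Then $\partial Q\sq\partial U\cup\partial Z_l\cup\partial Z_{l-1}$, so $d(Q)\le27k$.

Otherwise $S$ avoids $\partial Z_{l-1}$, since all vertices of $U\cap\partial Z_{l-1}$ are larger than $v$. Then $S$ also avoids $Z_{l-1}$, as a path in $S$ from $Z_{l-1}$ to $v$ would meet $\partial Z_{l-1}$. Hence $S\sq P_l\sm\partial Z_{l-1}\sq U_l$, and $v$ is also the maximum of $S$ under $<_l$. Take a set $Q$ with $S\sq Q\sq U_l$ and $d(Q)\le27k$ whose maximum under $<_l$ is $v$. Every vertex of $Q$ lies in $Z_{l-1}$ or in $P_l\sm\partial Z_{l-1}$, so $v$ is the maximum of $Q$ in the order on $U$ as well.
\end{proof}

\section{From orders to monotone strategies}\label{sec:monotone}

\begin{theorem}\label{thm:monotone}
Let $K\ge1$. If $V$ is $K$-tame under some linear order, then $\dw(G)\le25K+2$.
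\end{theorem}

The component of the robber lies in a set $Q$ with small boundary, and the cops would like to confine him to $Q$. They cannot simply occupy $\partial Q$. He could leave $Q$ before they land, and they would then be tied to vertices that they do not want to hold. Instead they shrink the part of the territory outside $Q$ gradually, along a chain of sets. If he escapes into one level of the chain, the only new cops inside his next region stand on that level, and fed sets will guarantee that there is room for them. Throughout this section $U$ denotes the current territory.

\subsection{Sweeping along a chain}

\begin{lemma}\label{lem:sweep}
Let $\emptyset=Z_0\subsetneq Z_1\subsetneq\dots\subsetneq Z_m$, put $P_l=Z_l\sm Z_{l-1}$, and let $P_m\sq Q\sq Z_m$. For $1\le l\le m$ let $F_l$ be a set with
\[
(\partial Z_{l-1}\cup\partial Q)\cap P_l\sq F_l\sq P_l.
\]
Assume that $d(Z_l)\le b$, $d(Q\cap Z_l)\le b$ and $|F_l|\le f$ for all $l$. Consider a position with $U\sq Z_m$, and let $X$ be the set $\partial U\cap Z_m$ in that position. Then $2b+2f+|X|$ cops can force, by finitely many monotone moves, either a capture or a position in which, for some $l$, the robber is in $P_l\sm F_l$ and one of the following holds:
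\begin{enumerate}[(A)]
\item $U\sq Q\cap Z_l$ and $\partial U\cap Q\cap Z_l\sq X\cup F_l$;
\item $l<m$, $U\sq Z_l$ and $\partial U\cap Z_l\sq X\cup F_l$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $F_0=\emptyset$ and, for $0\le s\le l\le m$,
\[
W(l,s)=(Q\cap Z_l)\cup Z_s,\qquad F(l,s)=(F_l\cap Q)\cup(F_s\sm Q).
\]
The cops store a pair $(l,s)$ with $s<l$ and maintain the invariant
\[
U\sq W(l,s)\qquad\text{and}\qquad\partial U\cap W(l,s)\sq X\cup F(l,s).
\]
It holds initially for $(m,m-1)$, since $W(m,m-1)=Z_m$. In each move the cops add $F(l,s)$. This preserves the invariant by \eqref{eq:add}, and it takes at most $d(W(l,s))+|X|+2f\le2b+2f+|X|$ cops.

We have $W(l,s)\sm W(l-1,s)=P_l\cap Q$, and every vertex of this set with a predecessor in $W(l-1,s)\sq Z_{l-1}$ lies in $F_l\cap Q$. So if the robber is in $W(l-1,s)$ after the move, then $U\sq W(l-1,s)$. Likewise, for $s\ge1$ we have $W(l,s)\sm W(l,s-1)=P_s\sm Q$, and every vertex of this set with a predecessor in $W(l,s-1)\sq Q\cup Z_{s-1}$ lies in $F_s\sm Q$. So if he is in $W(l,s-1)$, then $U\sq W(l,s-1)$. There are three cases.

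\smallskip\noindent\textbf{Case 1:} $s\ge1$ and the robber is in $W(l,s-1)$. This set avoids $F_s\sm Q$, so the invariant holds for $(l,s-1)$.

\smallskip\noindent\textbf{Case 2:} $s=0$ and the robber is in $P_l$. He is in $Q$ and not on a cop, hence not in $F_l$, and (A) holds.

\smallskip\noindent\textbf{Case 3:} neither of these. Then he is in $W(l-1,s)$, and if $s\ge1$ he is in $P_s\sm Q$ and hence not in $F_s$. The set $W(l-1,s)$ avoids $F_l$. If $l-1>s$, the invariant holds for $(l-1,s)$. If $l-1=s$, then $s\ge1$ because $W(0,0)=\emptyset$, and (B) holds with index $s$ because $W(s,s)=Z_s$.

\smallskip
Every move that does not end the procedure decreases $l+s$.
\end{proof}

\subsection{The strategy}

We now prove Theorem~\ref{thm:monotone}. ``Tame'' means $K$-tame under the given order. The cops play in phases and store a set $W$. Let $X=\partial U\cap W$, and let $D$ be the component of $G[W]$ that contains the robber. At the start of every phase the following invariants hold.
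\begin{itemize}
\item[] \textbf{(Frame)} $U\sq W$, the set $W$ is tame, and $d(W)\le\frac72K+1$.
\item[] \textbf{(Sparse)} $X$ is sparse in $W$.
\item[] \textbf{(Count)} $|X\sm D|\le5K$.
\end{itemize}
They hold at the beginning of the play with $W=V$ and $X=\emptyset$. We describe one phase. It is finite and monotone, uses at most $25K+2$ cops, and, unless the robber is captured, restores the invariants with a smaller set $W$. This proves the theorem.

\paragraph*{The protected set.}
First replace $W$ by the set of vertices reachable from $D$ in $G[W]$. This set is closed in $W$ and contains $U$, $X$ and $D$, so the invariants persist by Lemma~\ref{lem:basic}. Now $W\sm D$ is closed in $W$.

Choose $Q$ with $D\sq Q\sq W$ and $d(Q)$ minimal. As $W$ is tame, $d(Q)\le K$. By Lemma~\ref{lem:basic}(1), $Q$ is thin for $W$. By (Sparse),
\begin{equation}\label{eq:XQ}
|X\cap Q|\le4K,
\end{equation}
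and hence $|X|\le9K$ by (Count).

\paragraph*{The chain.}
Put $X_0=X\sm D$ and consider sets fed by $X_0$ and $Y=\partial Q$. Their boundaries have size at most $\frac52K+K=\frac72K$. Let $A_1=W\sm D$. Given $A_p$, let $B_p$ be an inclusion-maximal fed subset of $A_p$. If $B_p=\emptyset$, stop. Otherwise put $A_{p+1}=B_p\sm\{\max B_p\}$.

Each $B_p$ is maximal for $A_p$ and thus thin for $A_p$. By Lemma~\ref{lem:basic} and induction, every $A_p$ is tame and satisfies $d(A_p)\le\frac72K+1$.

For each $p$, list the components $C_1,C_2,\dots$ of $G[A_p]$ so that no edge leads from an earlier one to a later one. The sets $\Delta_i=C_1\cup\dots\cup C_i$ are closed in $A_p$. So they are tame and $d(\Delta_i)\le\frac72K+1$. The sets $B_p\cup\Delta_i$, for $i\ge0$, increase from $B_p$ to $A_p$.

Let $\emptyset=Z_0\subsetneq\dots\subsetneq Z_m=W$ be the chain formed by $W$ and all sets $B_p\cup\Delta_i$, for all $p$, without repetitions. Then $d(Q\cap Z_l)\le d(Z_l)\le7K+1$ for all $l$. The differences $P_l=Z_l\sm Z_{l-1}$ are of three kinds.
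\begin{enumerate}[(i)]
\item $P_m=D$. It meets neither $\partial A_1$ nor $\partial Q$, and we put $F_m=\emptyset$.
\item $P_l=\{\max B_p\}$. We put $F_l=P_l$.
\item $P_l=C_i\sm B_p$, where $Z_l=B_p\cup\Delta_i$ and $Z_{l-1}=B_p\cup\Delta_{i-1}$. We put $F_l=(\partial B_p\cup\partial Q)\cap P_l$. This set contains $\partial Z_{l-1}\cap P_l$, because no edge leads from $\Delta_{i-1}$ to $C_i$.
\end{enumerate}
In case (iii), tameness of $A_p$ gives a set $R$ with $C_i\sq R\sq A_p$ and $d(R)\le K$. Lemma~\ref{lem:maximal}(2) for this set shows $|F_l|\le K$. Furthermore, $X_0$ is sparse in $A_p$, so by Lemma~\ref{lem:maximal}(2) and (3) every $R\sq A_p$ satisfies $|X_0\cap R|+|F_l\cap R|\le4d(R)-e_{B_p}(R)$. Thus
\begin{equation}\label{eq:sparse}
X_0\cup F_l\text{ is sparse in }A_p.
\end{equation}

\paragraph*{Moves of the cops and update of $W$.}
The cops play according to Lemma~\ref{lem:sweep}. For this they need at most $2(7K+1)+2K+9K=25K+2$ cops. If the robber is not captured, he ends up in $P_l\sm F_l$ for some $l$. So $P_l$ is of kind (i) or (iii). We define the new set $W'$ and write $X'=\partial U\cap W'$ for the territory $U$ at the end of the phase.

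\smallskip\noindent\textbf{Case I:} $l=m$. Then (A) holds, so $U\sq Q$ and $\partial U\cap Q\sq X$. The cops add the vertex $\max Q$, for which $5K+1$ cops suffice by \eqref{eq:XQ}. Put $W'=Q\sm\{\max Q\}$. This set is tame by Lemma~\ref{lem:basic}(4), contains the new territory, and has $d(W')\le K+1$. Since $X'\sq X\cap Q$, the set $X'$ is sparse in $W'$ and has at most $4K$ elements.

\smallskip\noindent\textbf{Case II:} $P_l=C_i\sm B_p$. We have $U\sq Z_l\sq A_p$, the robber is in $C_i$, and $\Delta_i$ is closed in $A_p$. Hence $U\sq\Delta_i$. Note also that $\Delta_i\sq Z_l$ and $X\cap Z_l\sq X_0$.

If (B) holds, put $W'=\Delta_i$. Then (Frame) holds. We have $X'\sq X_0\cup F_l$, so (Sparse) follows from \eqref{eq:sparse}. The component of the robber in $G[W']$ is $C_i$, and it contains $F_l$. So the part of $X'$ outside this component lies in $X_0$, which gives (Count).

If (A) holds, put $W'=Q\cap\Delta_i$. As $Q$ is thin for $W$, the set $W'$ is thin for $\Delta_i$, hence tame, and $d(W')\le d(\Delta_i)$. This gives (Frame). We have $X'\sq(X_0\cap Q)\cup F_l$. So (Sparse) follows from \eqref{eq:sparse}, and $|X'|\le4K+K$ by \eqref{eq:XQ}.

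\smallskip
In all cases $W'\subsetneq W$. This completes the proof of Theorem~\ref{thm:monotone}, and with it the proof of Theorem~\ref{thm:main}.\qed

\section{Kelly-width}\label{sec:kelly}

An order with small supports is tame, which proves one half of the conjecture of Hunter and Kreutzer.

\begin{corollary}
Every graph satisfies $\dw(G)\le25\cdot\kw(G)+2$.
\end{corollary}
\begin{proof}
Take an order that witnesses the Kelly-width. Let $S$ be strongly connected, $v=\max S$, and let $Q$ be the set of vertices reachable from $v$ in the subgraph induced by $\{u\mid u\le v\}$. Then $S\sq Q$, and $\partial Q$ is the support of $v$. So $V$ is $\kw(G)$-tame, and Theorem~\ref{thm:monotone} applies.
\end{proof}

The other half is false. In particular, the tame orders in Theorem~\ref{thm:order} cannot be replaced by orders with bounded supports.

\begin{theorem}\label{thm:kelly}
For every $n\ge2$ there is a graph $H_n$ with $\dw(H_n)\le6$ and $\kw(H_n)>n$.
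\end{theorem}
\begin{proof}
Take a rooted tree whose root has depth $0$ and whose leaves have depth $n$. Every inner node has $n+1$ \emph{old} children, and every node of depth at most $n-2$ has in addition $n+1$ \emph{new} children. If the path from the root to a node $t$, including $t$, contains a new node, let $c(t)$ be the last one and call its parent $a(t)$ the \emph{anchor} of $t$.

The graph $H_n$ has a vertex $z_t$ for every node $t$ and a vertex $h_t$ for every inner node $t$. It has edges
\begin{itemize}
\item from $z_c$ to $z_t$ and to $h_t$, for every child $c$ of $t$;
\item from $h_t$ to $z_\ell$, for every leaf $\ell$ below $t$;
\item from $z_\ell$ to $z_c$, for every leaf $\ell$ that has an anchor and every child $c$ of $a(\ell)$.
\end{itemize}

\smallskip\noindent\emph{Kelly-width.}
Suppose that in some order all supports have fewer than $n$ elements. We walk down the tree, keeping a node $t$ and a final segment $M$ of the order such that
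\begin{enumerate}[(a)]
\item $z_s\notin M$ for every node $s$ other than the root on the path from the root to $t$, including $t$;
\item $z_\ell\in M$ for every leaf $\ell$ that is reached from $t$ by passing to old children only.
\end{enumerate}
We start at the root, with $M$ containing all vertices. Let $t$ have depth at most $n-2$. If fewer than $n$ children $c$ of $t$ have $z_c\in M$, go to an old child with $z_c\notin M$. Otherwise shrink $M$ until exactly $n$ children have $z_c\in M$. Every leaf $\ell$ with anchor $t$ has $z_\ell\in M$, for otherwise these $n$ vertices would belong to the support of $z_\ell$. So we can go to a new child with $z_c\notin M$. In both cases (a) and (b) are preserved.

We arrive at a node $t$ of depth $n-1$. By (b), the vertices of its $n+1$ children lie in $M$. Let $z_\ell$ be the smallest of them. For each of the $n$ nodes $p$ on the path from the root to $t$, condition (a) gives a path from $z_\ell$ to $h_p$ whose inner vertices are outside $M$, and thus smaller than $z_\ell$. If all these $h_p$ are larger than $z_\ell$, they belong to its support. If some $h_p$ is smaller, then the vertices of the other $n$ children of $t$ belong to its support. Both are contradictions.

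\smallskip\noindent\emph{DAG-width.}
For an inner node $t$, let $I_t$ consist of $h_t$ and all vertices $z_s$ and $h_s$ with $s$ strictly below $t$. If $t$ has an anchor, put
\[
J_t=\{z_c\mid c\text{ is a child of }a(t)\},\qquad C_t=\{z_t,\,z_{c(t)},\,z_{a(t)},\,h_{a(t)}\}.
\]
Otherwise put $J_t=\emptyset$ and $C_t=\{z_t\}$. The set $U_t=(I_t\cup J_t)\sm C_t$ satisfies $\partial U_t\sq C_t$.

Suppose that the cops occupy $C_t$ and the robber is in $U_t$. For the root this is achieved in one move. A further cop is placed on $h_t$. If the robber is then in $I_c$ for an inner child $c$ of $t$, one more cop is placed on $z_c$. If he is still in $I_c$, the cops keep only $C_c$ and continue with $c$ in place of $t$. This is monotone, because $C_c\sq C_t\cup\{h_t,z_c\}$ and $U_c$ contains no vertex of the latter set.

In all remaining cases he is in $J_t$ or on a vertex $z_c$ for a child $c$ of $t$. If $c$ is a leaf, the sixth cop is placed on $z_c$, and he can only flee to $J_t$. Each of the other vertices in question has just two successors, both occupied. The cops keep these two and place a third cop on the robber.
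\end{proof}

\section{Discussion and future work}

We have shown that DAG-width, non-monotone DAG-width and the least $K\ge1$ for which the graph has a $K$-tame order are within constant factors of each other. Up to a constant factor, monotonicity can thus be ignored when one proves upper bounds on DAG-width, for one robber or for several. Kelly-width, in contrast, is strictly more restrictive.

We made no attempt to optimize the constant. The best $c$ with $\dw(G)\le c\cdot\nmdw(G)$ for all $G$ is at least $4/3$ by~\cite{KO08} and at most $677$, and we do not know its value. When a monotone strategy is already given, the constant in Theorem~\ref{thm:PR}(1) remains the better one.

Two further questions are left open. Of the two measures asked about at the end of~\cite{PR17}, we have dealt with directed tree-width, but we do not know whether the powerset construction preserves bounded Kelly-width. By Theorem~\ref{thm:kelly}, this does not follow from the results on DAG-width. It would also be interesting to know whether the game with $r$ robbers is itself monotone up to a factor that does not depend on $r$.

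\begin{thebibliography}{99}

\bibitem{AKKRS15}
S.~Akhoondian Amiri, \L.~Kaiser, S.~Kreutzer, R.~Rabinovich and S.~Siebertz.
Graph searching games and width measures for directed graphs.
In \emph{STACS 2015}, pages 34--47.

\bibitem{Bar06}
J.~Bar\'at.
Directed path-width and monotonicity in digraph searching.
\emph{Graphs and Combinatorics} 22 (2006), 161--172.

\bibitem{BDHK06}
D.~Berwanger, A.~Dawar, P.~Hunter and S.~Kreutzer.
DAG-width and parity games.
In \emph{STACS 2006}, pages 524--536.

\bibitem{BDHKO12}
D.~Berwanger, A.~Dawar, P.~Hunter, S.~Kreutzer and J.~Obdr\v z\'alek.
The DAG-width of directed graphs.
\emph{J. Combin. Theory Ser. B} 102 (2012), 900--923.

\bibitem{BS91}
D.~Bienstock and P.~Seymour.
Monotonicity in graph searching.
\emph{J. Algorithms} 12 (1991), 239--245.

\bibitem{Com26}
C.~Comin.
Explicit strongly polynomial bounds for mean-payoff and parity games.
arXiv:2612.09645, 2026.

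\bibitem{HK08}
P.~Hunter and S.~Kreutzer.
Digraph measures: Kelly decompositions, games, and orderings.
\emph{Theoret. Comput. Sci.} 399 (2008), 206--219.

\bibitem{JRST01}
T.~Johnson, N.~Robertson, P.~Seymour and R.~Thomas.
Directed tree-width.
\emph{J. Combin. Theory Ser. B} 82 (2001), 138--154.

\bibitem{KKRS14}
\L.~Kaiser, S.~Kreutzer, R.~Rabinovich and S.~Siebertz.
Directed width measures and monotonicity of directed graph searching.
arXiv:1408.4745, 2014.

\bibitem{KO08}
S.~Kreutzer and S.~Ordyniak.
Digraph decompositions and monotonicity in digraph searching.
arXiv:0802.2228, 2008.

\bibitem{PR17}
B.~Puchala and R.~Rabinovich.
Parity games, imperfect information and structural complexity.
arXiv:1703.00683, 2017.

\bibitem{Rei84}
J.~H.~Reif.
The complexity of two-player games of incomplete information.
\emph{J. Comput. System Sci.} 29 (1984), 274--301.

\bibitem{ST93}
P.~Seymour and R.~Thomas.
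Graph searching and a min-max theorem for tree-width.
\emph{J. Combin. Theory Ser. B} 58 (1993), 22--33.

\end{thebibliography}

\end{document}
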